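\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\def \p {\partial}
\def \eps {\varepsilon}
\def \la {\lambda}
\def \La {\Lambda}
\def \intx {\mathring{X}}
\def \mcn {{\mathcal N}}
\def \mck {{\mathcal K}}
\def \mcv {{\mathcal V}}
\def \mr {{\mathbb R}}
\def \mc {{\mathbb C}}
\def \dci {\dot C^\infty(X)}
\def \re {\operatorname{Re}}
\def \im {\operatorname{Im}}
\def \tr {\operatorname{tr}}

\begin{document}
\title[The Number of Resonances of AHM]{The Number of Resonances of Asymptotically Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We bound the number of resonances of an arbitrary even asymptotically hyperbolic manifold in terms of the normal derivatives of the metric at infinity, and show that the bound is optimal in every Gevrey class. For $C^\infty$ metrics, even non-trapping ones, we show that the counting function can grow arbitrarily fast and that there is no universal resonance free region beyond strips.
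\end{abstract}
\maketitle

\section{Introduction}

The model for the spaces considered here is the unit ball in $\mr^{n+1}$, $n\geq 1$, with the Poincar\'e metric. In terms of $x=2(1-|z|)/(1+|z|)$ and $\omega=z/|z|$, this metric is
\[
g=\frac{dx^2+(1-x^2/4)^2\,d\omega^2}{x^2}.
\]
More generally, let $X$ be a compact connected manifold with boundary, of dimension $n+1$. Its interior $\intx$, with a metric $g$, is an asymptotically hyperbolic manifold (AHM) if, for some product decomposition near $\p X$,
\begin{equation}\label{prod}
g=\frac{dx^2+h(x)}{x^2}\quad\text{on } (0,x_0]\times\p X,
\end{equation}
where $h(x)$ is a family of metrics on $\p X$ which is $C^\infty$ up to $x=0$. We put $h_0=h(0)$. The metric is even if $h(x)=H(x^2)$ with $H(\mu)$ smooth up to $\mu=0$. It is non-trapping if every geodesic tends to $\p X$ in both directions.

Let $\Delta_g\geq 0$ be the Laplacian. For even metrics the resolvent
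\[
R(s)=(\Delta_g-s(n-s))^{-1},\qquad \re s>n,
\]
continues meromorphically to $\mc$, by the work of Mazzeo and Melrose \cite{MM} and Guillarmou \cite{Gu1}. Its poles are the resonances. The multiplicity of a resonance $s_0$ is the dimension of the space of principal parts at $s_0$ of the functions $R(s)f$, $f\in C_0^\infty(\intx)$. For $s_0\neq n/2$ this is the usual rank of the residue of $(2s-n)R(s)$. We write $\mcn_g(r)$ for the number of resonances with $|s-n/2|\leq r$, counted with multiplicity.

We want to know how large $\mcn_g(r)$ can be, and how much the geodesic flow says about the position of the resonances. For compactly supported perturbations of Euclidean space of odd dimension $n+1$ both questions have classical answers: the counting function is $O(r^{n+1})$, and smooth non-trapping perturbations have logarithmic resonance free regions, see \cite{Vo,DZ}.

Much work has gone into the corresponding questions for AHM. S\'a Barreto and Wang \cite{SW} described the scattering relation, the sojourn times and the distance function up to infinity. This is the geometric input for the semiclassical parametrices and high energy estimates initiated by Melrose, S\'a Barreto and Vasy \cite{MSV}, see also \cite{CH}. (It also leads to an inverse problem \cite{GGSU}, which we do not address.) Vasy \cite{Va} proved that an even non-trapping AHM has finitely many resonances in each half-plane $\re s>-C$, and Datchev and Dyatlov \cite{DD} counted resonances in strips in the presence of hyperbolic trapping. Bounds in large discs have required special ends. For constant curvature near infinity, Guillop\'e and Zworski \cite{GZ1,GZ2} obtained polynomial bounds, and the bound $O(r^{n+1})$ in all dimensions is due to Cuevas and Vodev \cite{CV} and Borthwick \cite{Bo}. Borthwick and Philipp \cite{BP} treated warped product ends. The most general result we know is that of J\'ez\'equel \cite{Je2}, who proved $\mcn_g(r)=O(r^{n+1})$ for real analytic ends. To our knowledge, no bound was known for a general even AHM, and it was open whether a polynomial one holds. We refer to \cite{Zw2} and \cite{Je2} for background.

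It turns out that the answer depends on the growth of the normal derivatives of $H$. Define
\begin{equation}\label{defLa}
\La(r)=1+\max_{1\leq j\leq r}\Big(\frac{1}{j!}\sup_{[0,x_0^2]\times\p X}|\p_\mu^jH|_{h_0}\Big)^{1/j}.
\end{equation}
Our first result, proved in Section \ref{upper}, is the following.

\begin{theorem}\label{thmA}
For every even AHM there is $C>0$ such that
\[
\mcn_g(r)\leq C\,r^{n+1}\La(33r)^{n/2},\qquad r\geq C.
\]
In particular, if $\sigma\geq1$ and
\begin{equation}\label{gevrey}
|\p_\mu^jH|_{h_0}\leq C_0^{j+1}(j!)^\sigma\quad\text{for all } j,
\end{equation}
then $\mcn_g(r)=O\big(r^{\,n+1+n(\sigma-1)/2}\big)$.
\end{theorem}

There is no assumption on the geodesic flow. The case $\sigma=1$ gives $O(r^{n+1})$ for all the classes of ends listed above, and it requires no analyticity in the tangential variables.

The main point of the proof is that, in the collar $\{\mu\leq c/\La(N+1)\}$, Vasy's operator becomes coercive for $|s-n/2|<N/4$ after it is differentiated $N$ times in $\mu$. The rest of the manifold is a compact region of volume $O(\La^{n/2})$, and a Fredholm determinant matches the two parts. The use of normal derivatives to move the threshold of the Fredholm theory is familiar from Warnick's work \cite{Wa} on quasinormal modes. Counting by singular values and Jensen's formula follows \cite{Vo,GZ2}.

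The factor $\La^{n/2}$ cannot be replaced by any function of $r$ that is independent of the metric. Let $\dci$ be the Fr\'echet space of real $C^\infty$ functions on $X$ that vanish to infinite order at $\p X$. If $u\in\dci$ and $g$ is even, so is $e^{2u}g$. In Section \ref{smooth} we prove

\begin{theorem}\label{thmB}
Let $(\intx,g)$ be an even AHM. Let $\Omega_j\subset\mc$ be nonempty open sets with $\sup_{\Omega_j}\re s\to-\infty$, and let $m_j$ be arbitrary positive integers. Let $U_j$ be the set of $u\in\dci$ such that $e^{2u}g$ has at least $m_j$ distinct resonances in $\Omega_j$. Then the set of $u$ that belong to all but finitely many $U_j$ is dense in $\dci$, and the set of $u$ that belong to infinitely many $U_j$ is a dense $G_\delta$.
\end{theorem}

\begin{cor}\label{corC}
Let $(\intx,g)$ be an even AHM, and let $\Phi$ and $\theta$ be increasing functions on $[0,\infty)$ which tend to infinity.
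\begin{enumerate}
\item For a dense set of $u\in\dci$ one has $\mcn_{e^{2u}g}(r)\geq\Phi(r)$ for all large $r$. For a residual set of $u$, the function $\mcn_{e^{2u}g}$ is not polynomially bounded.
\item If $g$ is non-trapping, there are arbitrarily small $u\in\dci$ such that $e^{2u}g$ is non-trapping and has infinitely many resonances in the region $\re s>-\theta(|\im s|)$.
\end{enumerate}
\end{cor}

Thus Vasy's theorem on strips is optimal, and there is no logarithmic resonance free region in general. This happens already for negatively curved metrics on the ball, arbitrarily close to the hyperbolic one. Strings of resonances produced by a weak distant reflector are well known in dimension one, see \cite{Zw1}. A similar contrast between the smooth and analytic categories was found for Ruelle resonances in \cite{Je1}.

Finally, in Section \ref{sharp} we show that the exponent in Theorem \ref{thmA} is exact.

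\begin{theorem}\label{thmD}
For every $n\geq1$ and $\sigma>1$ there is a non-trapping even AHM of dimension $n+1$ which satisfies \eqref{gevrey} and
\[
\limsup_{r\to\infty}\,r^{-(n+1+n(\sigma-1)/2)}\,\mcn_g(r)>0 .
\]
\end{theorem}

The exponent can be anticipated from the product end $h(x)=h_0$. Take $s=n/2-m$ with $m>0$, and separate variables using an eigenfunction of $\Delta_{h_0}$ with eigenvalue $\la^2$. The solution which decays towards the interior is $x^{n/2}K_m(\la x)$, and the outgoing solution is
\begin{equation}\label{outgoing}
x^{n/2}I_{-m}(\la x)=x^{n/2}\Big(I_m(\la x)+\frac2\pi\sin(\pi m)K_m(\la x)\Big).
\end{equation}
Condition \eqref{gevrey} allows a perturbation of size $e^{-Cm}$ at $x^2\approx m^{1-\sigma}$. Such a perturbation turns $K_m$ into $K_m+\varrho I_m$, where $|\varrho|$ is roughly $e^{-Cm}K_m/I_m$ evaluated there. This is large when $\la$ is less than a small multiple of $m^{1+(\sigma-1)/2}$. The condition for a resonance, $\frac2\pi\varrho\sin\pi m=1$, then has a solution near each integer $m$. For $m\approx r$ this gives about $r$ resonances for each of about $r^{n+n(\sigma-1)/2}$ eigenfunctions. Section \ref{sharp} makes this computation rigorous. Real resonances of this kind were used for lower bounds in \cite{BCHP}.

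\section{The parametrix at infinity, the determinant and the upper bound}\label{upper}

We begin with three known facts about the resolvent of an even AHM.
\begin{itemize}
\item[(R1)] For $a>0$, the family $R(s):x^{a/2}L^2\to x^{-a/2}L^2$ is meromorphic in $\re s>(n-a)/2$, with poles of finite rank \cite{MM,Gu1}.
\item[(R2)] For $f\in C_0^\infty(\intx)$, the restriction of $x^{-s}R(s)f$ to the collar is meromorphic in $\mc$, with values in the $C^\infty$ functions of $(\mu,y)\in[0,x_0^2]\times\p X$, where $\mu=x^2$. See \cite{Va} or \cite[Chapter 5]{DZ}.
\item[(R3)] There is no resonance with $\re s=n/2$, except possibly $s=n/2$ \cite{Ma,GrZw}.
\end{itemize}
We also use that $(\intx,g)$ has bounded geometry. Throughout the paper
\[
\nu=s-\frac n2,\qquad \zeta=s(n-s)=\frac{n^2}4-\nu^2,
\]
and $dy$, $\nabla_y$, $\operatorname{div}$ refer to $h_0$. In this section $N$ is a large integer, and constants never depend on $N$.

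Set $J=(\det H/\det h_0)^{1/2}$ and $A=JH^{-1}$. We rescale the collar by
\[
\mu=\eps\tau,\quad 0\leq\tau\leq1,\qquad \eps=\eps_0/\La(N+1),
\]
and denote $\p_\tau$ by $\p$ or by a prime. Given $\delta>0$, we can choose $\eps_0$, independently of $N$, so that
\begin{equation}\label{coef}
|\p^j(J-1)|+|\p^j(A-h_0^{-1})|\leq j!\,\delta^{j+1},\qquad 0\leq j\leq N+1 .
\end{equation}
Indeed, by \eqref{defLa}, the Taylor polynomial of $H$ of degree $N+1$ at any $\mu\in[0,\eps]$ stays in a fixed small complex neighborhood of $h_0$ on the disc of radius $c/\La(N+1)$. In that neighborhood $J$ and $A$ are bounded holomorphic functions of $H$. Cauchy's inequalities give \eqref{coef} for $j\geq1$, and the case $j=0$ follows by integration.

Since
\[
\Delta_g=-(x\p_x)^2+(n-x\p_x\log J)\,x\p_x+x^2\Delta_{h(x)},
\]
a direct computation gives $(\Delta_g-\zeta)(\tau^{s/2}F)=\tau^{s/2+1}J^{-1}P(s)F$, where
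\begin{equation}\label{defP}
P(s)F=-4(\tau JF')'-4\nu JF'-2sJ'F-\eps\operatorname{div}(A\nabla_yF).
\end{equation}
This is Vasy's operator, restricted to $\mu\geq0$. The proof of Theorem \ref{thmA} rests on the following left inverse for it.

\begin{lemma}\label{leftinv}
If $\delta$ is small enough, there is a family of operators
\[
Q(s):H^N([0,1]\times\p X)\longrightarrow C^1([0,1];L^2(\p X)),
\]
holomorphic in $|\nu|<N/4$, such that $Q(s)P(s)F=F$ whenever $F\in C^\infty([0,1]\times\p X)$ vanishes near $\tau=1$, and
\begin{equation}\label{Qbound}
\|Q(s)f\|_{C^1([0,1];L^2)}\leq\frac{C}{(N-2)!}\|\p^Nf\|_{L^2(d\tau dy)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\langle\cdot,\cdot\rangle_b$ and $\|\cdot\|_b$ be the inner product and norm of $L^2(\tau^{b-1}d\tau dy)$. If $w=0$ at $\tau=1$, integration by parts gives $b\|w\|_b^2=-2\re\langle\tau w',w\rangle_b$. Therefore
\begin{equation}\label{hardy}
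\|w\|_b\leq\frac2b\|w'\|_{b+2}\leq\frac2b\|w'\|_b,\qquad \|\tau w'+bw\|_b=\|w'\|_{b+2}.
\end{equation}
Let $q$ be one of $J-1$, $J'$, $A-h_0^{-1}$. Suppose that $k\leq N\leq b$, that $\delta\leq1/4$, and that $\p^iw=0$ at $\tau=1$ for $i<k$. By Leibniz's rule, \eqref{coef} and \eqref{hardy},
\begin{equation}\label{mult}
\|\p^k(qw)\|_b\leq\sum_{j=0}^k\binom kj(j+1)!\,\delta^{j+1}\Big(\frac2b\Big)^j\|\p^kw\|_b\leq4\delta\|\p^kw\|_b .
\end{equation}

Let $\mcv$ be the completion of the space of smooth $F$ with $\p^jF=0$ at $\tau=1$ for $j\leq N$, in the norm
\[
\|F\|_\mcv^2=\|G'\|_{N+2}^2+\eps\|\nabla_yG\|_{N+1}^2,\qquad G=\p^NF .
\]
For smooth $F,\tilde F$ in this space, put $B_s(F,\tilde F)=\langle\p^NP(s)F,\tilde G\rangle_{N+1}$. We integrate by parts once in the first and last terms of \eqref{defP}. There are no boundary terms, and we obtain
\begin{align*}
B_s(F,\tilde F)={}&4\big\langle\tau\p^N(JF')+N\p^{N-1}(JF'),\,\tau\tilde G'+N\tilde G\big\rangle_N
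-4\nu\big\langle\tau\p^N(JF'),\tilde G\big\rangle_N\\
&-2s\big\langle\tau\p^N(J'F),\tilde G\big\rangle_N+\eps\big\langle\p^N(A\nabla_yF),\nabla_y\tilde G\big\rangle_{N+1}.
\end{align*}
By \eqref{hardy}, $N\|G\|_N\leq2\|G'\|_{N+2}$. This and \eqref{mult} show that, for $|\nu|<N/4$, the form $B_s$ differs from
\[
4\langle\tau G'+NG,\tau\tilde G'+N\tilde G\rangle_N-4\nu\langle\tau G',\tilde G\rangle_N+\eps\langle\nabla_yG,\nabla_y\tilde G\rangle_{N+1}
\]
by at most $C\delta\|F\|_\mcv\|\tilde F\|_\mcv$. When $F=\tilde F$, the first term here equals $4\|G'\|_{N+2}^2$. The modulus of the second is at most $8|\nu|N^{-1}\|G'\|_{N+2}^2\leq2\|G'\|^2_{N+2}$. Hence, for small $\delta$, the form $B_s$ is bounded on $\mcv$ and
\[
\re B_s(F,F)\geq\tfrac12\|F\|_\mcv^2 .
\]

By the Lax--Milgram theorem there is a unique $Q(s)f\in\mcv$ such that
\[
B_s(Q(s)f,\tilde F)=\langle\p^Nf,\tilde G\rangle_{N+1}\quad\text{for all }\tilde F\in\mcv,
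\]
and $\|Q(s)f\|_\mcv\leq C\|\p^Nf\|_{L^2}$. It is holomorphic in $s$ because $B_s$ is affine in $s$, and uniqueness gives $Q(s)P(s)F=F$. Finally, elements of $\mcv$ satisfy
\[
F(\tau)=\frac{(-1)^N}{(N-1)!}\int_\tau^1(\tau'-\tau)^{N-1}G(\tau')\,d\tau' .
\]
Since $\tau'-\tau\leq\tau'$, the Cauchy--Schwarz inequality bounds $F(\tau)$ and $F'(\tau)$ in $L^2(\p X)$ by $\|G\|_N/(N-2)!$. This proves \eqref{Qbound}.
\end{proof}

We now fix $\delta$ and $\eps_0$. Let $\chi(\tau)$ be a smooth function, equal to $1$ for $\tau\leq1/4$ and to $0$ for $\tau\geq3/4$, with $|\p^j\chi|\leq(CN)^j$ for $j\leq N+2$. Such functions exist by \cite[Theorem 1.4.2]{Ho}.

\begin{lemma}\label{normal}
Let $|\nu|<N/4$, and let $w$ be a smooth solution of $P(s)w=0$ on $[1/8,7/8]\times\p X$. Then
\[
\|Q(s)[P(s),\chi]w\|_{C^1([0,1];L^2)}\leq C^N\|w\|_{L^2([1/8,7/8]\times\p X)} .
\]
\end{lemma}

\begin{proof}
Let $\eta=1/(8N+8)$ and $\Sigma_j=[1/8+j\eta,7/8-j\eta]\times\p X$. Set $E_{-1}=\|w\|_{L^2(\Sigma_0)}$ and, for $0\leq j\leq N$,
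\[
E_j=\|\p^{j+1}w\|_{L^2(\Sigma_{j+1})}+\sqrt\eps\,\|\nabla_y\p^jw\|_{L^2(\Sigma_{j+1})},\qquad S_j=\sum_{i=1}^{j+1}N^iE_{j-i}.
\]
Choose $\vartheta(\tau)$ supported in $\Sigma_j$, equal to $1$ on $\Sigma_{j+1}$, with $0\leq\vartheta\leq1$ and $|\vartheta'|\leq CN$. Apply $\p^j$ to the equation and pair it with $\vartheta^2\p^jw$. This gives
\[
4\big\langle\p^j(\tau Jw'),(\vartheta^2\p^jw)'\big\rangle+\eps\big\langle\p^j(A\nabla_yw),\vartheta^2\nabla_y\p^jw\big\rangle
=\big\langle\p^j(4\nu Jw'+2sJ'w),\vartheta^2\p^jw\big\rangle .
\]
The $i$-th derivatives of $\tau J$, $J$, $J'$ and $A$ are bounded by $C\,i!$, and $\binom ji i!\leq N^i$. Moreover $N\|\p^jw\|_{L^2(\Sigma_j)}\leq S_j$ and $|s|\leq CN$. Thus the quantity
\[
Y_j=\|\vartheta\p^{j+1}w\|+\sqrt\eps\|\vartheta\nabla_y\p^jw\|
\]
satisfies $Y_j^2\leq C(Y_jS_j+S_j^2)$, and so $E_j\leq Y_j\leq CS_j$. By induction, $E_j\leq(C'N)^{j+1}E_{-1}$ for a sufficiently large constant $C'$.

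The commutator
\[
[P(s),\chi]w=-4(\tau J\chi'w)'-4\tau J\chi'w'-4\nu J\chi'w
\]
is supported in $\Sigma_{N+1}$ and has no tangential derivatives. Leibniz's rule now gives
\[
\|\p^N[P(s),\chi]w\|_{L^2}\leq(CN)^{N+2}E_{-1}.
\]
The lemma follows from \eqref{Qbound}, since $N^N\leq e^NN!$.
\end{proof}

Next we match the collar with the rest of the manifold. Let $\tau_1\leq1/64$ be a constant, to be chosen below. Let $\psi=\psi_0(\tau/\tau_1)$, where $\psi_0$ is a fixed smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. We extend $\psi$ by $1$ outside the collar, and regard the complement of the collar as part of $\{\tau\geq1\}$. Put
\[
Z_0=\{\tau_1\leq\tau\leq2\tau_1\},\qquad Y=\{\tau\geq\tau_1/2\}.
\]
Let $\Delta_Y$ be the Dirichlet Laplacian of $g$ on $Y$, and let $R_Y=(\Delta_Y-\zeta)^{-1}$. On $L^2(Z_0,dg)$ we define
\begin{equation}\label{defK}
\mck(s)=[\Delta_g,\psi]\,\tau^{s/2}Q(s)[P(s),\chi]\,\tau^{-s/2}R_Y,\qquad|\nu|<N/4 .
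\end{equation}
This makes sense because $[\Delta_g,\psi]=b_1\tau\p_\tau+b_0$, where $b_0,b_1$ are supported in $Z_0$ and bounded independently of $N$ and $\tau_1$.

By elliptic regularity, $R_Y$ maps $L^2(Z_0)$ to every Sobolev space on $\{1/8\leq\tau\leq7/8\}$. So $\mck(s)$ is a meromorphic family of trace class operators, and
\[
d(s)=\det(I-\mck(s))
\]
is meromorphic. Its poles lie where $\zeta$ is an eigenvalue of $\Delta_Y$. As $R_Y$ has simple poles in $\zeta$, an eigenvalue of multiplicity $k$ contributes poles of $d$ of total order at most $2k$. Write
\[
M=N^n\eps^{-n/2},\qquad\omega(s)=\min\big(1,N^{-2}\operatorname{dist}(\zeta,[0,\infty))\big),\qquad s_*=\frac n2+\frac N{16}.
\]

\begin{prop}\label{detprop}
One can choose $\tau_1$, independently of $N$, so that for all large $N$
\[
\log|d(s)|\leq CNM\omega(s)^{-3/4}\quad\text{if }|\nu|<N/4,\qquad\qquad \log|d(s_*)|\geq-CM .
\]
Moreover, every resonance $s_0$ with $|s_0-n/2|<N/4$ and $s_0(n-s_0)\notin[0,\infty)$ is a zero of $d$, of order at least its multiplicity.
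\end{prop}

\begin{proof}
In the collar, $dg=\frac12\eps^{-n/2}\tau^{-n/2-1}J\,d\tau dy$. Applying Lemma \ref{normal} to $w=\tau^{-s/2}R_Yv$, we find
\begin{equation}\label{Knorm}
\|\mck(s)v\|\leq C^N\tau_1^{\re\nu/2}\|R_Yv\|_{L^2(\{\tau\geq1/8\},dg)},
\end{equation}
with $C$ independent of $\tau_1$. Also $\|R_Y\|\leq(\omega N^2)^{-1}$, and $\omega(s_*)\geq c$. Since $\re\nu=N/16$ at $s_*$, we can fix $\tau_1$ so that $\|\mck(s_*)\|\leq1/2$ for all large $N$. From now on constants may depend on $\tau_1$.

To estimate the singular values $\varsigma_j(\mck(s))$, we factor $R_Y$ through $N$ thin layers. For $1\leq k\leq N$ let
\[
Z_k=\Big\{\frac1{16}+\frac{2k-1}{32N}\leq\tau\leq\frac1{16}+\frac{2k}{32N}\Big\}.
\]
Let $\psi_k(\tau)$ pass from $0$ to $1$ across $Z_k$, with $|\p^j\psi_k|\leq C_jN^j$, and define
\[
T_k=[\Delta_g,\psi_k]R_Y:L^2(Z_{k-1})\longrightarrow L^2(Z_k).
\]
If $v\in L^2(Z_0)$ and $u=R_Yv$, then $\psi_ku=R_Y[\Delta_g,\psi_k]u$. Moreover $\psi_k=1$ near $Z_{k+1}$, and $\psi_N=1$ on $\{\tau\geq1/8\}$. It follows that
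\begin{equation}\label{factor}
R_Yv=R_YT_N\cdots T_1v\quad\text{on }\{\tau\geq1/8\}.
\end{equation}

The layer $Z_k$ has $g$-thickness $O(1/N)$, its cross-section has volume $O(\eps^{-n/2})$, and its distance to $Z_{k-1}$ is at least $c/N$. So it is covered by at most $CM$ balls of radius $c'/N$, whose doubles have bounded overlap and do not meet $Z_{k-1}$. We rescale each ball to unit size. There $N^{-2}(\Delta_g-\zeta)$ is uniformly elliptic, and both it and $N^{-2}[\Delta_g,\psi_k]$ have uniformly smooth coefficients. By interior regularity, $T_k$ maps into the direct sum of the rescaled spaces $H^{2n+2}$ of these balls, with norm at most $C/\omega$. The embedding $H^{2n+2}\to L^2$ on a ball of dimension $n+1$ has singular values $O(j^{-2})$. Therefore
\[
\varsigma_j(T_k)\leq C\omega^{-1}(M/j)^2,\qquad j\geq1 .
\]
Horn's inequality \cite[Chapter II]{GK} states that $\prod_{i\leq j}\varsigma_i(TT')\leq\prod_{i\leq j}\varsigma_i(T)\varsigma_i(T')$. Together with $j!\geq(j/e)^j$, it gives
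\[
\varsigma_j(T_N\cdots T_1)\leq\Big(\prod_{i\leq j}\varsigma_i(T_N\cdots T_1)\Big)^{1/j}\leq\big(C\omega^{-1}(M/j)^2\big)^N .
\]
By \eqref{Knorm}, \eqref{factor} and the min-max principle, and since $N+1\leq3N/2$,
\begin{equation}\label{sing}
\varsigma_j(\mck(s))\leq(M'/j)^{2N},\qquad M'=C\omega^{-3/4}M .
\end{equation}
Weyl's inequality now yields
\[
\log|d(s)|\leq\sum_j\log\big(1+\varsigma_j(\mck(s))\big)\leq\int_0^\infty\log\big(1+(M'/t)^{2N}\big)\,dt\leq CNM' .
\]
At $s_*$ all the singular values are at most $1/2$, and their sum is at most $CM$ by \eqref{sing}. Hence $\log|d(s_*)|\geq-CM$.

It remains to prove the statement on resonances. Near $s_0$ the families $R_Y$ and $\mck$ are holomorphic. For $f\in C_0^\infty(\intx)$ put
\[
u(s)=R(s)f,\qquad F(s)=\tau^{-s/2}u(s),\qquad v(s)=[\Delta_g,\psi]u(s).
\]
By (R2), Lemma \ref{leftinv} applies to $\chi F$, and we have
\begin{equation}\label{match}
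\psi u=R_Y(v+\psi f),\qquad\chi F=Q(s)\big([P(s),\chi]F+\chi J\tau^{-s/2-1}f\big).
\end{equation}
Since $\psi=1$ near the support of $\chi'$ and $\chi=1$ near $Z_0$, these identities show that $(I-\mck(s))v(s)$ is holomorphic at $s_0$. They also show that $u$ is holomorphic at $s_0$ if and only if $v$ is. So the multiplicity of $s_0$ is at most the dimension of the space of principal parts of those meromorphic germs $v$ for which $(I-\mck)v$ is holomorphic. By the Gohberg--Sigal factorization \cite{GS}, this dimension is the order of vanishing of $d$ at $s_0$.
\end{proof}

We can now finish the proof of Theorem \ref{thmA}.

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $N=\lceil32r\rceil$, so that $N+1\leq33r$ for $r\geq2$. We apply Jensen's formula to $d$ on the disc $|s-s_*|\leq N/8$, which lies in $\{|\nu|<N/4\}$.

On the boundary circle $|\nu|\geq N/16$, and so $\omega(s)\geq c|\re\nu|/N$ for large $N$. The circle crosses the line $\re\nu=0$ at a fixed nonzero angle. Thus the mean of $\omega^{-3/4}$ over it is bounded, and the mean of $\log|d|$ is at most $CNM$.

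The poles of $d$ have $\nu\in i\mr\cup[-n/2,n/2]$, so they are at distance at least $N/32$ from $s_*$. Those in the disc come from eigenvalues of $\Delta_Y$ below $N^2$. The Dirichlet heat kernel is dominated by that of $\intx$, which has bounded geometry. Hence the number of these eigenvalues is at most
\[
e\,\tr e^{-\Delta_Y/N^2}\leq CN^{n+1}\operatorname{Vol}(Y)\leq CNM .
\]

Each zero with $|\nu|\leq N/32$ is within $3N/32$ of $s_*$, and contributes at least $\log(4/3)$ to Jensen's formula. With the lower bound for $|d(s_*)|$, we conclude that there are at most $CNM$ such zeros. By (R3), only finitely many resonances have $\zeta\in[0,\infty)$. Proposition \ref{detprop} therefore gives
\[
\mcn_g(r)\leq CNM+C\leq Cr^{n+1}\La(33r)^{n/2}.
\]
Under \eqref{gevrey} one has $\La(r)=O(r^{\sigma-1})$, which gives the last assertion.
\end{proof}

\section{Resonances generated by perturbations near infinity}\label{smooth}

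Extend $x$ to a function with $0<x\leq1$ on $\intx$. For a function or a tensor $u$, and $a>0$, set
\[
|u|_a=\sum_{j\leq a+2}\sup\,x^{-a}|\nabla^ju|_g .
\]
These norms increase with $a$ and define the topology of $\dci$. The two lemmas below say that resonances with $n-2\re s<a$ are stable under perturbations which are small in $|\cdot|_a$, whereas such perturbations can create many resonances with $n-2\re s>a$.

\begin{lemma}\label{stable}
Let $s_1$ be a resonance of an even AHM $g$, let $a>\max(0,n-2\re s_1)$, and let $D$ be a neighborhood of $s_1$. If $g'-g$ vanishes to infinite order at $\p X$ and $|g'-g|_a$ is small enough, then $g'$ has a resonance in $D$. For rotationally symmetric metrics on the ball, the same holds for the restriction of the resolvent to each space of spherical harmonics.
\end{lemma}

\begin{proof}
We may assume that $D$ is a disc with closure in $\re s>(n-a)/2$, and that $R_g$ has no pole on $\p D$. Let $E=\Delta_{g'}-\Delta_g$. By (R1) and elliptic regularity, $ER_g(s)$ has norm $O(|g'-g|_a)$ on $x^{a/2}L^2$ for $s\in\p D$. The identity
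\[
R_{g'}(s)(I+ER_g(s))=R_g(s)
\]
holds for $\re s>n$, and then by continuation. It shows that $R_{g'}\to R_g$ uniformly on $\p D$ as $|g'-g|_a\to0$. If $R_{g'}$ were holomorphic in $D$ along such a sequence, then $R_g$ would be holomorphic there by the maximum principle. In the symmetric case all these operators commute with the projections onto spherical harmonics.
\end{proof}

For the second lemma we need the structure of the resolvent kernel on the blown-up space $X\times_0X$ of \cite{MM}. Let $\rho_{\rm ff}$ be a defining function of the front face. The kernel of $R(s)$ with respect to $dg$ has the form
\begin{equation}\label{MMkernel}
R(s)=R_0(s)+(xx')^sG(s),\qquad G(s)=\rho_{\rm ff}^{-2s}F_1(s)+F_2(s).
\end{equation}
Here $R_0(s)$ is a $0$-pseudodifferential operator of order $-2$, supported near the lifted diagonal and bounded on $L^2$, while $F_1(s)\in C^\infty(X\times_0X)$ and $F_2(s)\in C^\infty(X\times X)$. All three depend meromorphically on $s$, see \cite{MM} and \cite[Section 2]{Gu2}. If $\re s<0$, then $G(s)$ is a continuous function on $X\times X$, and it depends continuously on $s$ away from the poles.

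On $\p X\times\p X$, off the diagonal, $(2s-n)G(s)$ is the kernel of the scattering matrix. The latter is a pseudodifferential operator with principal symbol
\[
2^{n-2s}\,\frac{\Gamma(n/2-s)}{\Gamma(s-n/2)}\,|\eta|_{h_0}^{2s-n},
\]
see \cite{JS,GrZw}. When $\re s<0$ its order has real part less than $-n$, so its kernel is continuous. Consequently, if $s$ is also non-real, $G(s)$ does not vanish identically on $\p X\times\p X$. It is symmetric there, because $R(s)$ is.

\begin{lemma}\label{create}
Let $g$ be an even AHM and let $a,\eta>0$. Let $\Omega\subset\mc$ be an open set containing a point with $n-2\re s>\max(a,n)$. For every $m$ there is a real $u\in C_0^\infty(\intx)$, with $|u|_a<\eta$, such that $e^{2u}g$ has at least $m$ distinct resonances in $\Omega$.
\end{lemma}

\begin{proof}
Let $u\in C_0^\infty(\intx)$ and $\varphi=e^{(n-1)u/2}$. Then
\[
\Delta_{e^{2u}g}-\zeta=e^{-2u}\varphi^{-1}(\Delta_g-\zeta+V)\varphi,\qquad V=-\varphi^{-1}\Delta_g\varphi+\zeta(1-e^{2u}).
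\]
Writing $\tilde R=\varphi R_{e^{2u}g}\varphi^{-1}e^{-2u}$, we have $(I-V\tilde R)(I+VR)=I$ as meromorphic families on $L^2(\Sigma)$, for any compact domain $\Sigma$ containing the support of $u$. The operator $VR$ is compact on that space. So a regular point of $R(s)$ at which $I+VR(s)$ is not invertible is a resonance of $e^{2u}g$.

Choose a non-real $s_0\in\Omega$ such that
\[
a_0=n-2\re s_0>\max(a,n),
\]
and such that the families in \eqref{MMkernel} and the scattering matrix are holomorphic at $s_0$. In particular $\re s_0<0$. Let $G_0$ be the restriction of $G(s_0)$ to $\p X\times\p X$. Since $G_0^2$ is continuous, symmetric and not identically zero, polarization provides a real $b\in C^\infty(\p X)$ with
\[
\iint b(y)b(y')G_0(y,y')^2\,dy\,dy'\neq0 .
\]
Choose also a real $\phi\in C_0^\infty((-1,1))$ with $\hat\phi=\int\phi(t)e^{(2s_0-n)t}dt\neq0$. We take
\[
u=u_T=e^{-a_0T}\phi(t)b(y),\qquad t=T+\log x,
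\]
where $T\to\infty$ through the multiples of $\pi/|\im s_0|$. Then $|u_T|_a=O(e^{(a-a_0)T})\to0$.

Let $s=s_0+w/T$, with $w$ in a compact set, and let $\Sigma=\{|t|\leq1\}$. On $\Sigma$ we have, uniformly,
\begin{gather*}
V=e^{-a_0T}\big(W(t)b(y)+o(1)\big),\qquad W=\tfrac{n-1}2(\phi''-n\phi')-2s_0(n-s_0)\phi,\\
dg=e^{nT}e^{-nt}(1+o(1))\,dt\,dy .
\end{gather*}
We identify $L^2(\Sigma)$ with the fixed space $L^2([-1,1]\times\p X,dt\,dy)$. The operator $VR_0$ has norm $O(e^{-a_0T})$. For the other term in \eqref{MMkernel} we use the continuity of $G$ and the identity $e^{-a_0T}e^{-(2s-n)T}=e^{-2w}$. It follows that
\begin{equation}\label{limit}
VR(s_0+w/T)\longrightarrow e^{-2w}K_\infty
\end{equation}
in operator norm, locally uniformly in $w$, where $K_\infty$ has the kernel
\[
W(t)b(y)\,e^{s_0t+(s_0-n)t'}\,G_0(y,y').
\]
Integration by parts gives $\int We^{(2s_0-n)t}dt=ns_0(2s_0-n-1)\hat\phi$. Hence
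\[
\tr K_\infty^2=\big(ns_0(2s_0-n-1)\hat\phi\big)^2\iint b(y)b(y')G_0(y,y')^2\,dy\,dy'\neq0 .
\]
By Lidskii's theorem, the Hilbert--Schmidt operator $K_\infty$ has an eigenvalue $\kappa\neq0$.

Thus $I+e^{-2w}K_\infty$ fails to be invertible at each of the infinitely many solutions of $e^{2w}=-\kappa$. Surround $m$ of these by disjoint discs on whose boundaries it is invertible. By \eqref{limit}, the inverses of $I+VR(s_0+w/T)$ are uniformly bounded on these boundaries for large $T$. If, along a sequence of $T$, they existed throughout one of the discs, they would be uniformly bounded there by the maximum principle. The limit would then be invertible at the center, which is false. So for large $T$ each disc contains a point $w$ such that $s_0+w/T$ is a resonance of $e^{2u_T}g$. These $m$ resonances lie in $\Omega$ when $T$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
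Each $U_j$ is open, by Lemma \ref{stable}. So the second assertion follows from the first and Baire's theorem.

To prove the first, we may shrink the $\Omega_j$ to discs whose closures have disjoint projections on the real axis. After discarding finitely many and reordering, there are numbers $n<a_1<a_2<\cdots\to\infty$ such that
\[
a_j<n-2\re s<a_{j+1}\quad\text{on }\Omega_j .
\]
Let $u_0\in\dci$, $a>0$ and $\eta>0$ be given. Discarding finitely many more discs, we may assume that $a_1>a$.

We construct $u_j=u_{j-1}+v_j\in U_j$ and $\eta_j>0$ inductively. Lemma \ref{create}, applied to $e^{2u_{j-1}}g$, gives $v_j$ with $u_j\in U_j$ and
\[
|v_j|_{a_j}\leq2^{-j}\min(\eta,\eta_1,\dots,\eta_{j-1}).
\]
Lemma \ref{stable} then gives $\eta_j$ such that every $u\in\dci$ with $|u-u_j|_{a_{j+1}}\leq\eta_j$ belongs to $U_j$. Since $a_j\to\infty$, the sequence $u_j$ converges in $\dci$. Its limit $u$ satisfies $|u-u_0|_a\leq\eta$ and $|u-u_j|_{a_{j+1}}\leq\eta_j$ for all $j$. So it lies in every $U_j$.
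\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
For (1), let $\Omega_j$ be the disc of radius $1/2$ centered at $n/2-j$, and take $m_j\geq\max(\Phi(j+2),e^j)$. For (2), let $\Omega_j$ be a disc in the region $-\theta(|\im s|)<\re s<-j$, and take $m_j=1$.

It remains to see that $e^{2u}g$ is non-trapping for small $u$. There is $x_1>0$ such that the hypersurfaces $\{x=\text{const}\}$ in $\{x\leq x_1\}$ are uniformly strictly convex for all these metrics. A geodesic which enters $\{x<x_1\}$ therefore tends to $\p X$. By compactness, all $g$-geodesics leave $\{x\geq x_1\}$ in a bounded time, and this persists for small $u$.
\end{proof}

\section{The counting function in Gevrey classes}\label{sharp}

We prove Theorem \ref{thmD} using metrics on $\mr^{n+1}$ of the form
\[
g=dt^2+f(t)^2d\omega^2,\qquad f(t)=t\ \text{ near }0,\qquad f'>0,\qquad f=e^{t+u}\ \text{ for }t\geq1 .
\]
They are non-trapping, because $f'>0$. With $x=e^{-t}$ and $\mu=e^{-2t}$ they have the form \eqref{prod}, with $H=e^{2u}d\omega^2$. The function $u$ will be a lacunary sum of bumps, which we now define.

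Fix $\sigma>1$. For a large integer $N$ let $\eps=N^{1-\sigma}$ and
\[
d_j=c\min(N^{-1},N^{\sigma-1}j^{-\sigma}),\qquad j\geq0,
\]
where $c=c(\sigma)$ is chosen so that $\sum d_j\leq1$. By \cite[Theorem 1.3.5]{Ho} there is a smooth $\phi_N\geq0$, supported in $[1,2]$, with $\int\phi_N=1$ and $|\phi_N^{(j)}|\leq2^j/(d_0\cdots d_j)$. Put
\[
u_N=e^{-3\sigma N}\phi_N(\mu/\eps).
\]
Since $N^{j+1}\leq j!\,e^{2N}$ and $j^{j+1}\leq j!\,e^{2j}$, we have
\begin{equation}\label{bump}
|\p_\mu^ju_N|\leq e^{-3\sigma N}C^{j+1}\max(N,j)^{\sigma(j+1)}\leq e^{-\sigma N}C_2^{j+1}(j!)^\sigma,
\end{equation}
with $C_2$ independent of $N$ and $j$. In particular, $|u_N|_a\to0$ as $N\to\infty$, for every $a$.

\begin{prop}\label{modes}
There is $\delta=\delta(n,\sigma)>0$ with the following property. Take a metric as above with $u=0$ for $t\geq t_0$, and replace $u$ by $u+u_N$, with $N$ sufficiently large. Let $\la^2$ be an eigenvalue of the Laplacian on the unit sphere such that
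\begin{equation}\label{range}
\tfrac12\delta N\eps^{-1/2}\leq\la\leq\delta N\eps^{-1/2}.
\end{equation}
Then the resolvent, restricted to the corresponding spherical harmonics, has at least $N-1$ distinct poles $s=n/2-m$ with $N<m<2N$.
\end{prop}

\begin{proof}
Let $t_1=-\frac12\log\eps$, so that $u_N$ is supported in $[t_1-1,t_1]$. We assume that $t_1\geq t_0+3$ and $\delta\leq e^{-2}/2$, and we write $z=\la e^{-t}$. Then $z\leq N/2$ on $[t_1-2,t_1]$. For $m\in[N,2N]$ we have $\zeta=n^2/4-m^2\leq-N^2/2$. Constants denoted by $C$ or $C_1$ depend only on $n$ and $\sigma$.

Let $w$ be the solution of
\[
(f^nw')'=f^n(\la^2f^{-2}+|\zeta|)w
\]
which is regular at $t=0$ and positive near it. Then $w>0$ and $w'>0$ for $t>0$. Where $f=e^t$, the equation is solved by
\[
w_K=e^{-nt/2}K_m(z),\qquad w_I=e^{-nt/2}I_m(z).
\]
The recurrence relations for Bessel functions, and their monotonicity in the order, give
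\begin{equation}\label{bessel}
\max(m,z-m)\leq-\frac{zK_m'(z)}{K_m(z)}\leq m+z,\qquad m\leq\frac{zI_m'(z)}{I_m(z)}\leq m+z .
\end{equation}
In particular $\kappa=w_K'/w_K>0$ and $w_I'<0$. So for $t\geq t_1$ the function $w$ is a nonzero multiple of $w_K+\varrho w_I$, where $\varrho=\varrho(m)$ is real and continuous in $m$. We claim that $\varrho<-2$ on $[N,2N]$ if $\delta$ is small.

For $t\geq t_0$ set $p=e^{nu_N}w'/w>0$. It satisfies
\begin{equation}\label{riccati}
p'=-np-e^{-nu_N}p^2+e^{(n-2)u_N}z^2+e^{nu_N}|\zeta|,
\end{equation}
and $\kappa$ satisfies the same equation with $u_N$ replaced by $0$. Thus $Z=p-\kappa$ solves
\begin{gather*}
Z'+\big(n+e^{-nu_N}(p+\kappa)\big)Z=q,\\
q=(1-e^{-nu_N})\kappa^2+z^2(e^{(n-2)u_N}-1)+|\zeta|(e^{nu_N}-1)\geq(n|\zeta|-z^2)u_N\geq u_N .
\end{gather*}
On $[t_1-2,t_1]$, equation \eqref{riccati} gives $p'\leq-\frac12p^2+CN^2$. Hence $p\leq CN$ on $[t_1-1,t_1]$, and also $\kappa\leq CN$ there by \eqref{bessel}. By Duhamel's formula, the source $q$ contributes at least
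\[
e^{-CN}\int u_N\,dt\geq2e^{-C_1N}
\]
to $Z(t_1)$. The initial value satisfies $Z(t_0)\geq-\kappa(t_0)\geq-C\la$. Since $\la/N\to\infty$, \eqref{bessel} gives $\kappa\geq c(t_0)\la$ on $[t_0,t_0+1]$. So the initial value contributes at least $-C\la e^{-c(t_0)\la}$. For large $N$ we conclude that
\[
Z(t_1)\geq e^{-C_1N}.
\]

At $t=t_1$ we have $z\leq\delta m$, and hence
\[
I_m(z)\leq\frac{(z/2)^me^z}{\Gamma(m+1)}\leq(2\delta)^m .
\]
The Wronskian identity $z(I_m'K_m-I_mK_m')=1$ and \eqref{bessel} give $I_mK_m\geq1/(2m+2z)$. Therefore, evaluating at $t_1$,
\[
-\varrho=\frac{K_m}{I_m}\cdot\frac{Z}{p-w_I'/w_I}\geq\frac{(2\delta)^{-2N}e^{-C_1N}}{CN^2}.
\]
This proves the claim, provided that $(2\delta)^2e^{C_1}\leq1/2$ and $N$ is large.

On our space of spherical harmonics, the kernel of the resolvent is the product of $w$ and the outgoing solution, divided by their Wronskian. For $t\geq t_1$ the outgoing solution is \eqref{outgoing}. So the resolvent has a pole whenever
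\[
\frac2\pi\sin\pi m=\frac1{\varrho(m)} .
\]
Since $|1/\varrho|<1/2<2/\pi$, this equation has a solution between any two consecutive half-integers in $[N,2N]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Start with $u=0$ and add bumps $u_{N_1},u_{N_2},\dots$ one at a time. We choose $N_k$ so large that the supports are disjoint, that $f'>0$, and that Proposition \ref{modes} applies at the $k$-th step.

The proposition provides finitely many poles at that step. In each space of spherical harmonics we surround them by disjoint discs contained in $|s-n/2|<2N_k$. Since $|u_N|_a\to0$ for every $a$, Lemma \ref{stable} allows us to choose the later $N_j$ so large that each of these discs still contains a pole, in the same space of harmonics, for the limiting metric with $u=\sum_ku_{N_k}$.

By \eqref{bump}, $u$ is a smooth function of $\mu$ with $|\p_\mu^ju|\leq C_2^{j+1}(j!)^\sigma$. So $g$ is even and $H=e^{2u}d\omega^2$ satisfies \eqref{gevrey}. The spherical harmonics in the range \eqref{range} span a space of dimension at least $c(N\eps^{-1/2})^n$. A pole in one space of harmonics contributes at least the dimension of that space to the multiplicity, and different spaces contribute independently. Therefore
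\[
\mcn_g(2N_k)\geq c\,N_k^{\,n+1+n(\sigma-1)/2},
\]
with $c>0$ independent of $k$.
\end{proof}

\end{document}
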